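# Hyperbolic surfaces and Fredholm determinants: the distance between two cusps

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine the law of the distance between two cusps of a Weil–Petersson random hyperbolic surface, in every genus and with any number of further cusps or geodesic boundaries. It is given by a finite sum of integrals of Mirzakhani's volume polynomials against Bessel functions. In genus zero the generating function is the logarithm of a Fredholm determinant. The two-point function then gives the potential of a Schrödinger operator whose spectral measure encodes the volumes. This is a continuous counterpart of the relation found by Bouttier and Guitter between distances in planar maps and continued fractions. The proof rests on an inclusion–exclusion over disjoint arcs, valid in any genus. As an application we obtain a Gumbel law at large genus.

## 1. Introduction

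### 1.1. General introduction

The moduli spaces of hyperbolic surfaces carry a natural finite measure, the Weil–Petersson measure, which makes them a continuous analogue of ensembles of random maps. Mirzakhani [2] showed that their volumes are computable polynomials in the boundary lengths, and explained how to integrate sums over simple closed geodesics. A distance is a minimum rather than a sum, so her method does not reach it directly. Most metric information is accordingly asymptotic, such as the law of the systole at large genus [3], or the convergence of spheres with many cusps to the Brownian sphere, proved by Budd and Curien [4].

The closest exact result is due to Budd, Meeusen and Zonneveld [5]. Confirming a prediction of [6], they used a bijection with trees to compute, in genus zero, the law of the *difference* of the distances from one cusp to two others. They present it as the first exact global metric statistic at fixed genus and number of boundaries. The law of the distance itself, known as the *two-point function*, has to our knowledge remained open, even for spheres.

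For planar maps, Bouttier and Guitter [1] discovered that the two-point function is hidden in the enumeration of maps with one boundary. The generating functions of the latter form a sequence of moments. The associated Jacobi matrix, or continued fraction, has the two-point function for its entries, which are thus ratios of Hankel determinants.

Here we carry this idea over to hyperbolic surfaces. The moments become Weil–Petersson volumes, the Hankel determinant becomes a Fredholm determinant, and the Jacobi matrix becomes a Schrödinger operator. The proof in [1] goes through labeled trees or slices. We instead interpret the expansion of the logarithm of the determinant as an inclusion–exclusion over disjoint arcs. This interpretation does not use planarity, and it solves the problem in all genera.

The results are stated in Sect. 1.2. The inclusion–exclusion is proved in Sect. 2 and integrated over moduli space in Sect. 3. The determinant is derived in Sect. 4. Sect. 5 treats large genus, Sect. 6 gives the simplest examples, and Sect. 7 contains some closing remarks.

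### 1.2. Overview of the main results

Fix $g,n\ge0$ with $2g+n\geq1$, and $\mathbf L\in[0,\infty)^n$. We consider the moduli space $\mathcal M=\mathcal M_{g,n+2}(0,0,\mathbf L)$ of hyperbolic surfaces $X$ of genus $g$ with two cusps $c_1,c_2$ and $n$ labeled *holes*. The $i$th hole is a geodesic boundary of length $L_i$, or a cusp if $L_i=0$.

The Weil–Petersson measure $dX$ is normalized as $\prod db\,d\tau$ in Fenchel–Nielsen lengths and twists [7]. Volumes are denoted by $V_{g,N}$, with the orbifold convention $V_{1,1}(b)=(b^2+4\pi^2)/48$.

Let $\mathsf d(X)$ be the distance between the horocycles of length one around $c_1$ and $c_2$. We encode its law by

$$F_{g,n}(t)=\int_{\mathcal M}\Phi(t-\mathsf d(X))\,dX,\qquad \Phi(u)=\iint_{h_1,h_2>0,\ h_1h_2\ge e^{-u}}e^{-h_1-h_2}\,\frac{dh_1}{h_1}\frac{dh_2}{h_2}.\tag{1.1}$$

One has $\Phi'(u)=2K_0(2e^{-u/2})$, and $\Phi''$ is the distribution function of the sum $G_1+G_2$ of two independent standard Gumbel variables. Hence

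$$F_{g,n}''(t)=V_{g,n+2}(0,0,\mathbf L)\ \mathbb P(\mathsf d+G_1+G_2\le t).$$

This smoothing loses no information, since for imaginary $s$

$$\int_{\mathcal M}e^{s\,\mathsf d(X)}dX=\frac1{\Gamma(1-s)^2}\int_{\mathbb R}e^{st}F'''_{g,n}(t)\,dt .\tag{1.2}$$

Our formula for $F_{g,n}$ involves the functions $\psi_k(\ell)=4K_{2ik}(2e^{-\ell/2})$, which satisfy $H\psi_k=k^2\psi_k$ for $H=-\partial_\ell^2+e^{-\ell}$. For a list $\boldsymbol\ell=(\ell_1,\dots,\ell_s)$ we set

$$C(b;\boldsymbol\ell)=\frac1\pi\int_0^\infty\cos(kb)\prod_j\psi_k(\ell_j)\,dk,\qquad \Pi(\boldsymbol\ell)=\int_0^\infty\frac{k\sinh 2\pi k}{2\pi^2}\prod_j\psi_k(\ell_j)\,dk,\tag{1.3}$$

where $\Pi$ is used only for $s\ge4$.

A *diagram* of type $(g,n)$ with $m$ edges consists of the following data:

- a ribbon graph with edges labeled $1,\dots,m$, all joining $c_1$ to $c_2$, that is, a cyclic order of the edges at each of the two vertices;
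- a partition of its faces into *pieces*;
- for each piece $P$, a genus $g_P$ and a set of holes $I_P$, these sets partitioning $\{1,\dots,n\}$.

If $P$ has $r$ faces, we put $\chi(P)=2-2g_P-r-|I_P|$. We require that $\sum_P\chi(P)-m=-(2g+n)$, and that no piece be a disk ($\chi=1$) with two sides. There are finitely many diagrams of each type.

Give edge $i$ a length $\ell_i$, and let $\boldsymbol\ell_f$ list the lengths of the sides of the face $f$. A piece with $\chi(P)<0$ has the weight

$$Z_P=\int_{\mathbb R_+^r}V_{g_P,r+|I_P|}(\mathbf b,\mathbf L_{I_P})\prod_{f\in P}C(b_f;\boldsymbol\ell_f)\,b_f\,db_f .\tag{1.4}$$

Three kinds of pieces remain. A disk has weight $\Pi(\boldsymbol\ell_f)$. A disk with one hole $i$ has weight $C(L_i;\boldsymbol\ell_f)$. An annulus between two faces has weight $\int_0^\infty C(b;\boldsymbol\ell_f)C(b;\boldsymbol\ell_{f'})\,b\,db$.

Our main result is that, **for all $g$, $n$, $\mathbf L$ and all real $t$,**

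$$\boxed{\,F_{g,n}(t)=\sum_{m\ge1}\frac{(-1)^{m-1}}{m!}\sum_{\substack{\text{diagrams}\\ \text{with }m\text{ edges}}}\ \int_{(-\infty,t]^m}\prod_PZ_P\ \prod_{i=1}^m\frac{d\ell_i}2\,}\tag{A}$$

We next sum over the number of holes. Let $\mu$ be a compactly supported finite measure on $[0,\infty)$, and set

$$F_g(t)=\sum_n\frac1{n!}\int F_{g,n}(t)\,d\mu^{\otimes n}(\mathbf L).$$

Such sums are understood as formal series graded by the degree in $\mu$. The role of the moments of [1] is played by the volumes of spheres with one distinguished boundary,

$$\omega(db)=\mu(db)+b\,db\sum_{n\ge2}\frac1{n!}\int V_{0,n+1}(b,\mathbf L)\,d\mu^{\otimes n}(\mathbf L).$$

From them we build the kernel

$$\Omega(\ell,\ell')=2\int K_0\Big(2\sqrt{e^{-\ell}+e^{-\ell'}+2e^{-(\ell+\ell')/2}\cosh(b/2)}\Big)\,\omega(db).\tag{1.5}$$

Writing $\Omega_t$ for its restriction to $(-\infty,t]$, we find in genus zero

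$$\boxed{\,F_0(t)=\log\det(1+\Omega_t)\,}\tag{B}$$

where the right-hand side means $\sum_{m\ge1}\frac{(-1)^{m-1}}m\operatorname{Tr}\Omega_t^m$. Thus $F_0''$ is a second logarithmic derivative of a determinant, just as the two-point function of [1] is the ratio $H_nH_{n-2}/H_{n-1}^2$ of Hankel determinants.

The analogue of the continued fraction expansion is that, in the formal sense made precise in Sect. 4.2,

$$-\partial_t^2+e^{-t}-2F_0''(t)\quad\text{has spectral measure}\quad\Big(\frac{k\sinh2\pi k}{4\pi^2}+\frac1{2\pi}\int\cos(kb)\,\omega(db)\Big)dk .\tag{C}$$

For $g\ge1$, the series $F_g$ is a finite sum of integrals involving $(1+\Omega_t)^{-1}$; see (4.3).

Finally, for fixed $n$ and $\mathbf L$ and every $x>0$, we prove

$$\lim_{g\to\infty}\mathbb P\big(\mathsf d>\log(4\pi^2g\,x)\big)=e^{-x}.\tag{D}$$

## 2. From the shortest arc to systems of disjoint arcs

In this section the surface $X$ is fixed, and we rewrite the condition $\mathsf d\le t$ as a signed count. We state the identity in Sect. 2.1, describe a surgery on arcs in Sect. 2.2, and turn it into an involution in Sect. 2.3. The surgery is the one used by Hatcher [8] to contract arc complexes. What matters here is that it decreases lengths when performed along a shortest arc.

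### 2.1. An inclusion–exclusion identity

An *arc* is a simple complete geodesic running from $c_1$ to $c_2$. Its length is measured between the horocycles of length one. If horocycles of lengths $h_1,h_2$ are used instead, all signed lengths decrease by $\log h_1h_2$.

Only finitely many arcs have length at most $t$. A shortest path between the two unit horocycles extends to an arc $\alpha_0$ of length $\mathsf d$.

A *system* is a set of pairwise disjoint arcs. Let $N_m(t)$ be the number of systems of $m$ arcs, all of length at most $t$, so that $N_0=1$. We claim that

$$\sum_{m\ge0}(-1)^mN_m(t)=\mathbf 1_{\mathsf d>t},\tag{2.1}$$

and that, for every $M\geq 0$,

$$\sum_{m=0}^{2M+1}(-1)^mN_m(t)\ \le\ \mathbf 1_{\mathsf d>t}\ \le\ \sum_{m=0}^{2M}(-1)^mN_m(t).\tag{2.2}$$

These are not the ordinary inclusion–exclusion formulas, since sets containing two crossing arcs are omitted.

### 2.2. Surgery along the shortest arc

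Let $\sigma$ be a system in which some arc crosses $\alpha_0$. There are finitely many crossings. Let $p$ be the first one along $\alpha_0$, starting from $c_1$, and let $\beta\in\sigma$ be the arc through $p$. Denote by $s$ the ray of $\alpha_0$ from $c_1$ to $p$.

The path which follows $s$ and then follows $\beta$ from $p$ to $c_2$ is embedded. It is therefore homotopic to an arc $\beta'$. This arc has three properties:

- (S1) $\beta'$ is strictly shorter than $\beta$;
- (S2) $\beta'$ crosses no arc of $\sigma$;
- (S3) $\beta'$ does not meet $s$.

For (S1), shrink the horocycles until $p$ lies outside both. This does not affect differences of lengths. Since $\alpha_0$ is a shortest path between the horocycles, $s$ is a shortest path from the first horocycle to $p$. The broken path is thus no longer than $\beta$. It has a corner at $p$, so $\beta'$ is strictly shorter.

For (S2), lift the broken path to the universal cover. Its two parts lie on lifts $\tilde s$ and $\tilde\beta$. Together with a lift $\tilde\beta'$ they bound a triangle $T$, with one finite vertex $\tilde p$ and two ideal vertices, which are the endpoints of $\tilde\beta'$.

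Consider a lift of an arc of $\sigma$, other than $\tilde\beta$. It avoids $\tilde\beta$ because $\sigma$ is a system, and it avoids $\tilde s$ by the choice of $p$. If it met the interior of $T$, then in each direction it would either cross $\tilde\beta'$ or tend to an endpoint of $\tilde\beta'$. This is impossible for a geodesic distinct from $\tilde\beta'$. So no lift of an arc of $\sigma$ meets the interior of $T$, and (S2) follows.

For (S3), note first that $\beta'\neq\beta$ by (S1), so $\beta'$ is disjoint from $\beta$ by (S2). In particular $p\notin\beta'$ and $\beta'\ne\alpha_0$.

Suppose that a lift $\hat s$ of $s$ crosses $\tilde\beta'$. Then $\hat s\ne\tilde s$, and $\hat s$ enters the interior of $T$. It cannot stop there, since its finite endpoint lies on a lift of $\beta$. It cannot tend to an endpoint of $\tilde\beta'$, a geodesic which it crosses. So it meets $\tilde s$ or $\tilde\beta$.

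The first case contradicts the simplicity of $\alpha_0$. In the second case the meeting point is a lift of $p$. As $\beta$ is simple, the only such point on $\tilde\beta$ is $\tilde p$, which forces $\hat s=\tilde s$. This contradiction proves (S3).

### 2.3. The involution

If $\mathsf d>t$, only the empty system is counted, and (2.1) and (2.2) are clear. Assume $\mathsf d\le t$. On the systems whose arcs all have length at most $t$, define a map $\iota$ as follows.

- If no arc of $\sigma$ crosses $\alpha_0$, add $\alpha_0$ when it is absent and remove it when it is present.
- Otherwise, do the same with $\beta'$.

By (S1) and (S2), the result is again a system of arcs of length at most $t$. In the second case it still contains $\beta$, and by (S3) its first crossing with $\alpha_0$ is still $p$. Hence $\iota$ is an involution, and it changes the number of arcs by one. This gives (2.1).

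In a sum truncated at $m=M$, the only uncancelled systems are those of size $M$ which $\iota$ enlarges. They all have the sign $(-1)^M$, which gives (2.2).

## 3. An explicit expression for the two-point function

We now integrate (2.1). This requires cutting the Weil–Petersson measure along arcs, with horocycles weighted by $e^{-h}$. That weight, the cutting along necks, and the Bessel formula (3.6) appear in the work of Goncharov and Sun [9]. Related formulas are familiar in Jackiw–Teitelboim gravity [10, 11]. Since (A) is an alternating sum, every constant matters, and we derive what we need.

### 3.1. Reminders on length coordinates

Besides holes of fixed lengths, we allow our surfaces to have *crowns*. A crown is a boundary component made of a cyclic chain of complete geodesics, its *sides*. Consecutive sides are asymptotic and form a *spike*.

The spikes, and the cusps $c_1,c_2$ when present, are called *vertices*, and each carries a horocycle. A geodesic joining two vertices has a signed length $\ell$, and a *$\lambda$-length* $\lambda=e^{\ell/2}$.

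Following Penner [12], horocycles of the hyperbolic plane are represented by nonzero vectors $\pm v\in\mathbb R^2$, with $\lambda=|\det(v,w)|$. We use two elementary facts.

- (H1) In an ideal triangle with $\lambda$-lengths $x,y,z$, the horocyclic segment at the vertex opposite to $z$ has length $z/(xy)$.
- (H2) In a crown with a single side $x$, whose holonomy $\gamma$ has trace $2\cosh(b/2)$, the horocyclic segment has length $2\cosh(b/2)/x$.

The second follows by applying the first to $\gamma^{-1}v,v,\gamma v$.

A *triangulation* of a surface $S$ cuts it, along geodesics between vertices, into ideal triangles and monogons containing one hole each. These cells are determined by their sides, and their gluing is fixed by matching horocycles. The lengths of the inner edges are therefore global coordinates on the Teichmüller space of $S$, with horocycles, at fixed sides and holes. We set

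$$\nu_S=\prod_{\text{inner edges }e}d\ell_e .$$

Any two triangulations are related by flips; see [8], and [13] for monogons, where the holes are treated as orbifold points. A flip in a quadrilateral obeys the Ptolemy relation. A flip in a bigon with sides $a,a'$ around a hole of length $L$ obeys

$$xx'=a^2+a'^2+2aa'\cosh(L/2),$$

as in [14]. This follows by computing one horocyclic segment in two ways with (H1) and (H2).

In both cases $\ell_e$ is replaced by $-\ell_e$ plus a function of the other coordinates. Thus $\nu_S$ does not depend on the triangulation. In particular, if a system of $m$ arcs cuts $X$ into pieces $P$, then

$$\nu_X=\prod_{i=1}^md\ell_i\,\prod_P\nu_P,\qquad \chi(X)=\sum_P\chi(P)-m.\tag{3.1}$$

### 3.2. Comparison with the Weil–Petersson measure

Let $\gamma$ be a simple closed geodesic of $S$, with length $b$ and twist $\tau$. Cutting along $\gamma$ creates holes of length $b$. Appendix A proves the following two rules.

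- (R1) If each side of $\gamma$ lies in a component of $S\setminus\gamma$ having a vertex, then $\nu_S=db\,d\tau\,\nu_{S\setminus\gamma}$.
- (R2) If $\gamma$ bounds a pair of pants with two holes, and $S'$ is the rest of the surface, then $\nu_S=2\,db\,d\tau\,\nu_{S'}$.

Consider a piece $P$ with $r$ crowns and $\chi(P)<0$. Each crown $f$ is homotopic to a closed geodesic, its *neck*. The region between the crown and its neck is its *collar*, whose measure we denote by $\nu_f$. Removing the collars leaves the *core* $Y$.

Apply (R1) to $r-1$ of the necks, and then to $g_P$ curves which do not disconnect the remainder. We are left with a planar surface having one crown and $1-\chi(P)$ holes. Now apply (R2) exactly $-\chi(P)$ times, the last curve being the last neck.

The curves used are the necks and a pants decomposition of $Y$. At each step, the origin of the twist depends only on the cut surface. The passage to Fenchel–Nielsen twists is therefore triangular with unit Jacobian, and

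$$2^{\chi(P)}\nu_P=dY\prod_{f\in P}db_f\,d\tau_f\,\nu_f .\tag{3.2}$$

An annulus between two crowns has $\nu_P=db\,d\tau\,\nu_f\nu_{f'}$, by (R1). A disk with one hole is itself a collar.

We can now treat $X$ itself, with horocycles of lengths $h_1,h_2$. Choose an arc $\alpha$, and the loop at $c_1$ which surrounds it, of $\lambda$-length $x$. The inside of the loop is a triangle with two sides glued along $\alpha$. The outside is a surface with a one-sided crown, of neck length $b$ and Euler characteristic $\chi(X)+1$. By (H1) and (H2),

$$h_2=\frac{x}{\lambda_\alpha^2},\qquad h_1=\frac{2+2\cosh(b/2)}{x}.\tag{3.3}$$

At fixed $b$ this gives $d\ell_\alpha\,d\ell_x=2\,d\log h_1\,d\log h_2$. Applying (3.2) to the outside, which for $(g,n)=(0,1)$ is just a collar, we obtain

$$2^{\chi(X)}\nu_X=dX\,\frac{dh_1}{h_1}\frac{dh_2}{h_2}.\tag{3.4}$$

### 3.3. Collars and polygons

Macdonald's product formula [15, §10.32] reads, for all complex $k$,

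$$\psi_k(\ell_1)\psi_k(\ell_2)=\int_{\mathbb R}\exp\Big(-\frac{\lambda_1^2+\lambda_2^2+\lambda^2}{\lambda_1\lambda_2\lambda}\Big)\psi_k(\ell)\,d\ell.\tag{3.5}$$

By (H1), the exponential is $e^{-h}$, where $h$ is the total horocyclic length in a triangle.

We claim that $C(b;\boldsymbol\ell)$ is the integral of $e^{-h}$ against $\nu_f$, for a collar with neck $b$ and sides $\boldsymbol\ell$. Indeed, this integral satisfies

$$2\int_0^\infty\cos(kb)\,C(b;\boldsymbol\ell)\,db=\prod_j\psi_k(\ell_j),\qquad k\in\mathbb C.\tag{3.6}$$

For one side, (3.6) follows from (H2) and $K_\nu(z)=\int_0^\infty e^{-z\cosh u}\cosh(\nu u)\,du$. Each further side adds one triangle, hence one application of (3.5). The integrals converge absolutely, by the case of imaginary $k$. Fourier inversion then gives the first formula in (1.3).

For two sides there is a single inner edge. Integrating over it gives

$$C(b;\ell,\ell')=4K_0\Big(2\sqrt{e^{-\ell}+e^{-\ell'}+2e^{-(\ell+\ell')/2}\cosh(b/2)}\Big).\tag{3.7}$$

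For an ideal polygon, (3.5) similarly shows that integrating $\int e^{-h}\nu$ against $\psi_k(\ell_s)\,d\ell_s$ gives $\prod_{j<s}\psi_k(\ell_j)$. The Kontorovich–Lebedev inversion formula [15, §10.43] is, in our normalization,

$$\int_0^\infty\psi_k(\ell)\psi_k(\ell')\,\frac{k\sinh2\pi k}{4\pi^2}\,dk=\delta(\ell-\ell').\tag{3.8}$$

It yields $2\int e^{-h}\nu=\Pi(\boldsymbol\ell)$. The factor $2$ is the factor $2^{\chi}$ of a disk.

We also need bounds. Put $w_\kappa(\ell)=K_{2\kappa}(e^{-\ell/2})$. For $\kappa>0$ this function is $O(e^{\kappa\ell})$, and it decays faster than any exponential as $\ell\to-\infty$. Clearly $\psi_{i\kappa}\le4w_\kappa$.

Shifting the contour by $i\pi/3$ in the integral for $K_{2ik}$ gives $|\psi_k|\le4e^{-2\pi k/3}w_0$ for $k\ge0$. Inserting this in (1.3) bounds $\Pi$ and $\sup_bC$ by constant multiples of $\prod_jw_0(\ell_j)$. Polynomials in $b$ are bounded by multiples of $\cosh\kappa b$, so that (3.6) at $k=i\kappa$ handles the integrals over necks. For every piece and every $\kappa>0$ we obtain

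$$0\le Z_P\le \text{const}\prod_{\text{sides of }P}w_\kappa(\ell).\tag{3.9}$$

### 3.4. Derivation of (A)

Consider

$$J_m(t)=\int_{\mathcal M}dX\iint N_m(t+\log h_1h_2)\,e^{-h_1-h_2}\,\frac{dh_1}{h_1}\frac{dh_2}{h_2}.\tag{3.10}$$

The integrand counts the systems whose lengths, measured from the horocycles of lengths $h_1,h_2$, are at most $t$.

Label the arcs, at the cost of a factor $1/m!$. The orbits of labeled systems under the pure mapping class group are exactly the diagrams. The exclusion of two-sided disks expresses that the arcs are distinct. The stabilizer of a labeled system is the product of the mapping class groups of its pieces.

The contribution of a diagram thus unfolds to an integral over $\ell_1,\dots,\ell_m\le t$ and over the moduli spaces of its pieces. By (3.1) and (3.4), the measure is

$$\prod_i\frac{d\ell_i}2\,\prod_P2^{\chi(P)}\nu_P .$$

The length $h_1+h_2$ is the sum of the horocyclic lengths in all the spikes, so the integrand factorizes over the pieces.

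In (3.2), the quotient by the Dehn twist along a neck restricts $\tau_f$ to an interval of length $b_f$. The core contributes its Weil–Petersson volume, and each collar contributes $C$. Hence $P$ contributes (1.4). The three exceptional pieces contribute the weights listed after (1.4).

Therefore $(-1)^{m-1}J_m(t)$ is the $m$th term of (A). It is finite by (3.9). By (2.1),

$$\sum_{m\ge1}(-1)^{m-1}N_m(t+\log h_1h_2)=\mathbf 1_{h_1h_2\ge e^{\mathsf d-t}} .$$

Integrating this finite sum and comparing with (1.1) establishes (A).

## 4. Study of the Fredholm determinant

We now sum (A) over the number of holes. This gives the determinant in genus zero (Sect. 4.1), its spectral interpretation (Sect. 4.2), and a finite formula in each higher genus (Sect. 4.3).

### 4.1. Genus zero

For $g=0$ the ribbon graph is planar, so its two cyclic orders are opposite. This leaves $(m-1)!$ graphs, each made of $m$ bigons arranged in a cycle. Each bigon is a piece by itself, of genus zero, and contains at least one hole.

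The sum over the distributions of the labeled holes factorizes into exponential generating functions. A bigon with sides $\ell,\ell'$ then has total weight $\int C(b;\ell,\ell')\,\omega(db)$, which equals $2\Omega(\ell,\ell')$ by (3.7). The $m$th term of (A) becomes $\frac{(-1)^{m-1}}{m}\operatorname{Tr}\Omega_t^m$. This proves (B).

### 4.2. The Schrödinger operator

The continuous version of the Gram–Schmidt procedure behind a continued fraction is the construction of Gelfand and Levitan [16], in the determinantal form discussed by Dyson [17]. In physics, orthogonalization has also been proposed as a way to define the length of a wormhole [18]. We give the short computation, order by order in $\mu$.

For $\ell\le t$, let $A(t,\ell)$ be the unique formal solution of

$$A(t,\ell)+\Omega(t,\ell)+\int_{-\infty}^tA(t,u)\,\Omega(u,\ell)\,du=0 .\tag{4.1}$$

Then $A(t,\cdot)=\sum_{m\ge1}(-1)^m\Omega_t^m(t,\cdot)$, and differentiating (B) gives $A(t,t)=-F_0'(t)$. Put

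$$U(t)=2\frac{d}{dt}A(t,t)=-2F_0''(t).$$

By (1.3) we have $H_\ell\Omega=H_{\ell'}\Omega$. Apply $H_t+U(t)-H_\ell$ to (4.1) and integrate twice by parts. The boundary terms at $-\infty$ vanish by (1.5). Those at $u=t$ add up to $-U(t)\Omega(t,\ell)$, which cancels the contribution of the middle term.

It follows that $E=(H_t+U(t)-H_\ell)A$ satisfies $E(t,\cdot)(1+\Omega_t)=0$, so that $E=0$. The same integration by parts now shows that

$$\varphi_k(t)=\psi_k(t)+\int_{-\infty}^tA(t,\ell)\psi_k(\ell)\,d\ell\qquad\text{satisfies}\qquad(H+U)\varphi_k=k^2\varphi_k.$$

Extend $A$ by zero for $\ell>t$. By (4.1), the kernel $(1+A)(1+\Omega)-1$ is supported on $\ell\ge t$. So is the kernel $(1+A)(1+\Omega)(1+A)^{\rm T}-1$. The latter is also symmetric, hence

$$(1+A)(1+\Omega)(1+A)^{\rm T}=1.\tag{4.2}$$

Let $\rho(dk)$ be the expression in (C), viewed as a formal series of distributions acting on even functions of $k$. By (1.3) and (3.8), $1+\Omega=\int\psi_k\otimes\psi_k\,\rho(dk)$. Then (4.2) is the completeness relation $\int\varphi_k\otimes\varphi_k\,\rho(dk)=1$ for the eigenfunctions of $H+U$. This is the meaning of (C).

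### 4.3. Higher genus

Let $g\ge1$, and call *planar bigon* a piece of genus zero with a single face, having two sides. In a diagram, such pieces form chains, and no chain closes up since $g\neq0$.

Collapse each maximal chain to one edge and forget the holes. The result is a diagram of type $(g,0)$. Conversely, every diagram of genus $g$ arises in a unique way by inserting chains and holes into such a diagram.

A chain of $j$ bigons replaces the weight $\frac12$ of an edge by $\frac12(-\Omega_t)^j$. Summing over $j\geq 0$ gives

$$F_g(t)=\sum_{m\ge1}\frac{(-1)^{m-1}}{m!}\sum_{\substack{\text{diagrams of type }(g,0)\\ \text{with }m\text{ edges}}}\int\prod_PZ_P[\mu]\,\prod_{i=1}^m\tfrac12(1+\Omega_t)^{-1}(\ell_i,\ell_i')\,d\ell_i\,d\ell_i' .\tag{4.3}$$

Here $\ell_i,\ell_i'\le t$ are the lengths seen from the left and from the right of edge $i$. The factor $Z_P[\mu]$ is the exponential generating function of the weights of $P$ with any number of added holes. The sum in (4.3) is finite.

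## 5. The limit of large genus

We now prove (D). Thanks to (2.2), it suffices to study each $N_m$ at fixed $m$.

We use two known estimates, for fixed $N$ and $g\to\infty$. The first is due to Mirzakhani and Zograf [19]:

$$V_{g,N}(\mathbf 0)\sim c\,(2g-3+N)!\,(4\pi^2)^{2g-3+N}g^{-1/2},\tag{5.1}$$

where $c>0$ does not depend on $N$. The second [3, 20] holds for all $\mathbf b$:

$$1-\frac{c_N}{g}\sum_ib_i^2\ \le\ \frac{V_{g,N}(\mathbf b)}{V_{g,N}(\mathbf 0)}\prod_i\frac{b_i/2}{\sinh(b_i/2)}\ \le\ 1 .\tag{5.2}$$

Fix $m\geq1$ and $x>0$. Put $t=\log(4\pi^2gx)$ and $V=V_{g,n+2}(0,0,\mathbf L)$.

### 5.1. Diagrams with a single piece

For large $g$ there is one such diagram for each of the $(m-1)!^2$ ribbon graphs. Its piece has Euler characteristic $\chi(X)+m$. By (5.1) and (5.2), the volume of its core with necks of length zero is asymptotic to $V(8\pi^2g)^{-m}$.

By (5.2), each neck is then integrated against $2\sinh(b/2)\,db$, up to a relative error $O(\sum_f b_f^2/g)$. By (3.6),

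$$0\le\prod_j\psi_{i/2}(\ell_j)-\int_0^\infty2\sinh(b/2)\,C(b;\boldsymbol\ell)\,db\le\prod_j\psi_0(\ell_j).$$

Each edge has two sides, and $\psi_{i/2}(\ell)\sim2e^{\ell/2}$ as $\ell\to\infty$. So in the leading term each edge contributes

$$\tfrac12\int_{-\infty}^t\psi_{i/2}(\ell)^2\,d\ell\sim2e^t=8\pi^2gx .$$

The terms containing $\psi_0$ are of lower order. For the remaining error, bound $b^2\sinh(b/2)$ by a multiple of $\cosh((\frac12+\epsilon)b)$ and use (3.6) again. The relative error is $O(g^{2m\epsilon-1})$, which tends to zero for small $\epsilon$.

Each of these diagrams thus contributes $Vx^m(1+o(1))$ to $m!\,J_m(t)$.

### 5.2. The other diagrams

Apart from the genera of the pieces, there are boundedly many choices. Suppose that $p\ge1$ pieces have $\chi<0$, and that $q$ pieces have $\chi\ge0$, of which $\delta$ are disks. The numbers $e_P=-\chi(P)$ of the first $p$ pieces add up to $e=2g+n-m+\delta$.

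For fixed $p$, the sum of $\prod(e_P-1)!$ over the compositions of $e$ into $p$ positive parts is $O((e-p)!)$. One of the pieces has genus of order $g$. By (5.1), the products of the volumes of the cores, with all boundary lengths zero, therefore sum to $O(Vg^{-m+\delta-(p-1)})$.

For these $p$ pieces, (5.2) and (3.6) give a factor $w_{1/2}$ per side, with constants independent of the genus. For the other $q$ pieces we use (3.9) with $\kappa=1/8$. They have at least $2q+2\delta$ sides in total, since a disk has at least four. The integration over the lengths then gives $O(g^{m-3(q+\delta)/4})$.

Since $\delta\le q$, the total is $O(Vg^{-(p-1)-q/2})$. This is $o(V)$ unless $p=1$ and $q=0$. We conclude that

$$J_m(t)/V\longrightarrow(m-1)!^2\,x^m/m!\,.\tag{5.3}$$

### 5.3. Removing the smoothing

Suppose that nonnegative nondecreasing functions $f_g$ satisfy

$$\int_0^\infty f_g(xh)\,e^{-h}\,\frac{dh}h\longrightarrow a\,(m-1)!\,x^m\qquad\text{for all }x>0.$$

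The left-hand side is the Laplace transform at $1/x$ of the measure $f_g(y)\,dy/y$. By the continuity theorem for Laplace transforms, these measures converge vaguely to $ay^{m-1}dy$. By monotonicity, $f_g(y)\to ay^m$ for all $y>0$.

Applying this remark twice to (3.10) and (5.3), once for each horocycle, we get

$$\mathbb E\,N_m(\log(4\pi^2gx))\longrightarrow x^m/m!\,.$$

Take expectations in (2.2), let $g\to\infty$, and then let $M\to\infty$. This establishes (D).

## 6. Spheres with three and four boundaries

For a pair of pants, the term of degree one in (B) gives $F_{0,1}'(t)=2K_0(4e^{-t/2}\cosh(L/4))$. This says that $e^{\mathsf d}=4\cosh^2(L/4)$, in agreement with (3.3).

For the sphere with four cusps, the law can be written without smoothing. Set $e^t=4\cosh^2T$ with $T\ge0$. By (3.3), an arc has length at most $t$ when the closed geodesic surrounding it has length at most $4T$. Hence

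$$\int_{\mathcal M} N_1(t)\,dX=\int_0^{4T}b\,db=8T^2 .$$

Two disjoint arcs, with $\lambda$-lengths $\lambda,\lambda'$, cut out two punctured bigons. There are no larger systems. By (H1) and (H2), the horocyclic segments of the $i$th bigon have lengths $(\lambda^{-1}+\lambda'^{-1})e^{\pm u_i}$, where $2u_i$ is the length of its inner edge up to a shift.

Put $y=(u_1-u_2)/2$ and $z=\ell-\ell'$. Then (3.1) and (3.4) give $dX=2\,dy\,dz$. Measured from the unit horocycles, the longer of the two arcs has $\lambda$-length $2(1+e^{|z|/2})\cosh y$. Integrating over $z$ and using (2.1), we find

$$\mathbb P(\mathsf d\le t)=\frac1{2\pi^2}\left(8T^2-16\int_0^\infty\log_+\Big(\frac{\cosh T}{\cosh y}-1\Big)dy\right),\tag{6.1}$$

where $\log_+u=\log\max(u,1)$.

As $T\to\infty$, the integral equals $T^2/2-\pi^2/8+o(1)$. The bracket therefore tends to $2\pi^2=V_{0,4}(\mathbf 0)$, as it must. This provides a check of the constants in Sect. 3.

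## 7. Conclusion and discussion

Formulas (A) and (1.2) give the law of the distance between two cusps for every topology and all boundary lengths. In genus zero, (B) and (C) show that the principle of [1] holds for hyperbolic surfaces: the volumes with one distinguished boundary determine the two-point function, through an inverse spectral problem.

Two questions are left open. First, our generating functions are formal. An analysis of the determinant near the critical value of $\mu$ should recover the two-point function of the Brownian sphere, in accordance with [4], together with its finite-size corrections. We have not carried out this analysis. Second, we have required both marked boundaries to be cusps. For two geodesic boundaries, ideal triangles would have to be replaced by right-angled hexagons, and (3.5) by a suitable product formula.

## Appendix A. Proof of (R1) and (R2)

Put $f=2\cosh(b/2)$. Choose a loop at a vertex, of $\lambda$-length $a$, which bounds a one-sided collar with neck $\gamma$.

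In case (R1), choose a disjoint loop $a'$ of the same kind on the other side of $\gamma$. The annulus between the two loops is triangulated by two edges $x,y$. In case (R2), the region enclosed by $a$ is triangulated by two loops $x,y$ around the holes, whose lengths we call $L_1,L_2$.

Complete these edges to a triangulation of $S$. The edges other than $x,y$ triangulate the cut surface. It therefore suffices to show that, with those edges fixed,

$$d\ell_x\,d\ell_y=2\epsilon\,db\,d\tau,$$

where $\epsilon=\frac12$ in case (R1) and $\epsilon=1$ in case (R2).

By (H2), the horocyclic segment in the spike of $a$ has length $f/a$. Computing it instead cell by cell gives $Q(x,y)=0$, where

$$Q=x^2+y^2-fxy+\begin{cases}aa'&\text{in case (R1)},\\ a^2+2ay\cosh(L_1/2)+2ax\cosh(L_2/2)&\text{in case (R2)}.\end{cases}$$

We have $f>2$, and $Q>0$ on the boundary of the positive quadrant. Since $Q$ vanishes somewhere inside the quadrant, the conic $Q=0$ is a nondegenerate hyperbola.

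Take a basis in which the holonomy of $\gamma$ is diagonal. The twist multiplies the vector $v$ of the vertex of $a$ by $\operatorname{diag}(e^{\tau/2},e^{-\tau/2})$, and leaves the other side of $\gamma$ fixed. In case (R1), $x$ and $y$ are linear in $v$. In case (R2) they are quadratic, of the form $\pm\det(v,\gamma_iv)$, with $\gamma_i$ the holonomy around a hole. In both cases

$$(x,y)=z_0+e^{\epsilon\tau}z_++e^{-\epsilon\tau}z_-$$

for some vectors $z_0,z_\pm$ independent of $\tau$. This nonconstant curve lies on the hyperbola, so $z_0$ is its center and $z_\pm$ span its asymptotic directions.

The affine vector field $(Q_y,-Q_x)$ vanishes at $z_0$ and has the same eigendirections. Its eigenvalues are $\pm\sqrt{f^2-4}=\pm2\sinh(b/2)$. Hence

$$(x_\tau,y_\tau)=\pm\frac{\epsilon}{2\sinh(b/2)}\,(Q_y,-Q_x).$$

Differentiating $Q=0$ with respect to $b$ gives $Q_xx_b+Q_yy_b=xy\sinh(b/2)$. It follows that $|x_by_\tau-y_bx_\tau|=\epsilon xy/2$. Since $d\ell_x\,d\ell_y=4\,dx\,dy/(xy)$, this proves both rules.
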